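\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\diff}{\mathrm{d}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Wave breaking from small data]{Wave breaking for the Burgers-Hilbert equation from arbitrarily small smooth periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that small data global regularity fails for the Burgers-Hilbert equation on the circle. For every $s\geq2$, every neighborhood of the origin in $H^s(\T)$ contains a nonempty open set of data whose solutions break in finite time. Earlier blow-up results for this equation require large data. The breaking solutions start near small time-periodic solutions, which we construct, and around which the quadratic nonlinearity is resonant.
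\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the Burgers-Hilbert equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{BH}
u_t+uu_x=\Hi u,\qquad \Hi u(x)=\frac1{2\pi}\,\mathrm{p.v.}\int_\T\cot\frac{x-x'}{2}\,u(x')\,\diff x',
\end{equation}
where the Hilbert transform $\Hi$ has symbol $-i\sgn k$. It describes waves on a vorticity front in a planar ideal fluid \cite{MW,BH}. It is the member $m(k)=1/|k|$ of the family of Whitham-type equations
\begin{equation*}
u_t+uu_x+m(D)u_x=0,
\end{equation*}
which also contains the Whitham equation and the fractional KdV equations.

Whitham \cite{W} asked whether the breaking of waves survives the addition of a weak dispersion. For steep data the answer is known to be yes. Hur and Tao \cite{HT,Hur} treated the Whitham equation and a range of fractional KdV equations. For \eqref{BH} on the line, Castro, C\'ordoba and Gancedo \cite{CCG} proved a loss of regularity, Saut and Wang \cite{SW} proved wave breaking, and Yang \cite{Y1,Y2} constructed asymptotically self-similar shocks. Oh and Pasqualotto \cite{OP} and Botelho, Nguyen and Roy \cite{BNR} cover wide classes of perturbations of the Burgers equation. In all these works the data are so large that the Burgers term dominates from the start.

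For small data the roles are reversed. The linear flow $e^{t\Hi}$ is $2\pi$-periodic, compression alternates with expansion, and the Burgers term averages to zero. Hunter and Ifrim \cite{HI} and Hunter, Ifrim, Tataru and Wong \cite{HITW} showed that data of size $\varepsilon$ in $H^2$ live for a time of order at least $\varepsilon^{-2}$, instead of $\varepsilon^{-1}$. On the circle there are small smooth traveling waves \cite{Hun}, and Castro, C\'ordoba and Zheng \cite{CCZ} obtained still longer lifespans near them; see \cite{DG,CGP} for large traveling waves. The computations of Biello and Hunter \cite{BH} indicate that small periodic solutions can nevertheless break. As far as we know this has not been proved in any space $H^s$, $s>3/2$. For some other weakly dispersive quasilinear equations on the circle, small solutions are known to transfer energy to high frequencies \cite{MM,LMMT}. Whether such a cascade can end in a singularity is raised in \cite{LMMT} as an open problem for water waves.

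We prove that no smallness condition, in any Sobolev norm, prevents wave breaking for \eqref{BH}. The breaking solution has three components.

The first is a small time-periodic solution. A short wave carried by it obeys \eqref{BH} with a time-dependent coefficient $b$ in front of the nonlinearity. We tune the periodic solution so that $b$ has a harmonic of frequency exactly one. The Burgers term then no longer averages to zero. The tuning is possible because of the sign of a sixth order term in the spectrum of the traveling waves.

The second component is a perturbation, as small as we wish, which uses this resonance to steepen like a solution of the Burgers equation. We cannot follow it up to a shock, since the averaging fails when its slope reaches a fixed small size. By then, however, it has compressed the characteristics by an arbitrarily large factor.

The third component is a long train of very short waves placed in the compressed region. Its slope grows like the square of the compression, whereas the slope of the second component grows only linearly. It therefore becomes steep first, and we show that it must break.

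Amplifying a small oscillation by a large Lagrangian deformation is an idea familiar from the Euler equations, see for instance Bourgain and Li \cite{BL}. Other borrowed tools are credited where they are used.

\section{The main results}

We recall that \eqref{BH} is locally well-posed in $H^s(\T)$ for $s>3/2$, and that a solution keeps its regularity as long as $u_x$ stays bounded. The mean of $u$ is conserved, and so are
\begin{equation*}
I_1(u)=\frac12\int u^2,\qquad I_2(u)=\int\Big(\frac12u|D|^{-1}u+\frac16u^3\Big),
\end{equation*}
where $|D|^{-1}$ annihilates constants. If $u$ is a solution, so are $u(-t,-x)$ and $u(t,x-ct)+c$.

A solution $u\in C([0,T^*);H^2(\T))$ is said to \emph{break} at the time $T^*<\infty$ if
\begin{equation*}
\sup_{t<T^*}\|u(t)\|_{L^\infty}<\infty\qquad\text{and}\qquad \liminf_{t\to T^*}\ \inf_{x\in\T}u_x(t,x)=-\infty .
\end{equation*}

\begin{theorem}[Breaking of small solutions]\label{th:main}
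For every $s\geq2$ and every $\varepsilon>0$ there is $\phi\in C^\infty(\T)$, of mean zero, with $\|\phi\|_{H^s}<\varepsilon$, such that the solution of \eqref{BH} with $u(0)=\phi$ breaks in finite time. The same is true for all data in a neighborhood of $\phi$ in $H^2(\T)$.
\end{theorem}

The proof rests on two further results. To state the first we pass to the Lagrangian coordinates of a given solution, in the spirit of \cite{HI,CCZ}. Let $u^0$ be a smooth solution and let $Y(t,\cdot)$ be increasing diffeomorphisms of $\T$ with $Y_t=u^0(t,Y)$. We call $f=Y_y\,w\circ Y$ the \emph{pull-back} of $w$. A change of variables shows that the pull-back of $\Hi w$ is $(\Hi+\cR)f$, where
\begin{equation}\label{R}
\cR f(y)=\frac1\pi\,\partial_y\int_\T\Lambda(y,y')f(y')\,\diff y',\qquad
\Lambda(y,y')=\log\frac{\sin\frac12(Y(y)-Y(y'))}{\sin\frac12(y-y')}.
\end{equation}
The kernel $\Lambda$ is smooth, and $u^0+w$ solves \eqref{BH} if and only if
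\begin{equation}\label{pull}
f_t+\tfrac12\partial_y(bf^2)=\Hi f+\cR f,\qquad b=Y_y^{-2}.
\end{equation}

\begin{theorem}[Resonant periodic solutions]\label{th:per}
There are arbitrarily small $\kappa>0$ for which \eqref{BH} has a real analytic solution $u^0(t,x)=u^0(-t,-x)$, periodic in time with frequency $\omega=1-2\kappa$, such that
\begin{equation*}
u^0=2\sqrt\kappa\cos(x-\omega t)+O(\kappa)\qquad\text{in every } C^k(\R\times\T).
\end{equation*}
One can choose $Y$ so that $Y_y$, $1/Y_y$ and all their derivatives are bounded on $\R\times\T$, and the following holds.
\begin{enumerate}
\item[(i)] There are $Z>0$ and bounded functions $B_1,B_2$ such that
\begin{equation*}
b(t,0)\cos t=Z+\dot B_1(t),\qquad b(t,0)\sin t=\dot B_2(t).
\end{equation*}
\item[(ii)] The solutions of $f_t=(\Hi+\cR)f$ with mean zero are $f=S(t)(I+t\cN)g$, where $g$ is any function of mean zero. Here $\cN$ is a bounded operator of rank two on $L^2$ which vanishes on odd functions, and $\cN^2=0$. The operators $S(t)^{\pm1}$ are bounded on $L^2$ uniformly in $t$, and for every $k\geq0$
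\begin{equation*}
\|S(t)^{\pm1}-e^{\pm t\Hi}\|_{H^{-k}\to H^k}\leq C_k\log^{2k}(2+|t|).
\end{equation*}
\item[(iii)] If $S(t)g$ is the pull-back of $w$, then $\|\cN g\|_{L^2}\approx\sum_{j=1}^2|I_j'(u^0(t))w|$, uniformly in $t$.
\end{enumerate}
\end{theorem}

The second result says that a wave train cannot stand a strong compression. It will be applied backward in time and is stated accordingly. Fix a real Schwartz function $\psi$ with $\psi(0)=1$ and with Fourier transform supported in $[-\frac12,\frac12]$. For $\sigma>0$, $N\geq1$ and $0<d\leq1/N$, let
\begin{equation}\label{train}
h_{\sigma,N,d}\ \text{ be the $2\pi$-periodization of }\ \sigma d^2\,\partial_x\Big(\psi\Big(\frac{x}{Nd}\Big)\cos\frac xd\Big).
\end{equation}
This is a train of about $N$ waves, with length of order $d$ and slope of order $\sigma$.

\begin{theorem}[Compression implies breaking]\label{th:break}
There is an absolute constant $\Gamma$ with the following property. Given $\sigma,A>0$ and $t_1\geq t_0+1$, there exist $N\geq1$ and $\theta\in(0,1/N]$ such that the following holds whenever $0<\ell\leq1$ and $0<d\leq\theta\ell$. Let $u^1$ be a smooth solution of \eqref{BH} on $[t_0,t_1]$ with
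\begin{equation}\label{hypA}
\|\partial_x^ju^1\|_{L^\infty}\leq A\ell^{1-j},\qquad j=1,2,3.
\end{equation}
Let $\dot x_*=u^1(t,x_*)$ and $\Theta(t)=\exp\int_{t_1}^tu^1_x(t',x_*(t'))\,\diff t'$, and assume that
\begin{equation}\label{hypB}
\sigma\,\Theta(t)^{-2}\geq\Gamma\qquad\text{for } t_0\leq t\leq t_0+1.
\end{equation}
Then no solution $u\in C([t_0,t_1];H^2(\T))$ of \eqref{BH} with the same mean as $u^1$ satisfies
\begin{equation}\label{hypC}
\big\|u(t_1)-u^1(t_1)-h_{\sigma,N,d}(\cdot-x_*(t_1))\big\|_{L^\infty}\leq d^3 .
\end{equation}
\end{theorem}

\begin{remark}
Since the set of data in Theorem \ref{th:main} is open, it contains trigonometric polynomials. The proof also shows that the orbit of each solution $u^0$ of Theorem \ref{th:per} is at distance zero, in every $H^s$, from the set of breaking data.
\end{remark}

We write $\|\cdot\|_p$ for the $L^p$ norm. We shall use Riesz's bound $\|\Hi\|_{L^p\to L^p}\leq Cp^2/(p-1)$, the Gagliardo-Nirenberg inequalities, and Calder\'on's commutator estimate \cite{Cal}
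\begin{equation}\label{Cal}
\|[v,\Hi]\partial_xw\|_p\leq C_p\|v_x\|_\infty\|w\|_p,\qquad 1<p<\infty.
\end{equation}
By scaling, the constants in Riesz's and Calder\'on's estimates do not depend on the length of the circle.

\section{Proof of Theorem \ref{th:main}}\label{sec3}

We assume Theorems \ref{th:per} and \ref{th:break}. Fix an integer $s\geq2$ and a solution $u^0$ from Theorem \ref{th:per} with $\sup_t\|u^0(t)\|_{H^s}<\varepsilon/2$. Constants may depend on $s$ and $u^0$. We construct the time reversal of the desired solution. It will be close to $u^0$ at a large time $T$, and it will not extend backward to a certain time $t_0$.

All perturbations have mean zero. With $f=S(t)g$, equation \eqref{pull} becomes
\begin{equation}\label{eqg}
\cM(g):=g_t+\tfrac12S^{-1}\partial_y\big(b(Sg)^2\big)=\cN g.
\end{equation}
Note that
\begin{equation}\label{diff}
\cM(g)-\cM(g')=w_t+S^{-1}\partial_y(vSw),\qquad w=g-g',\quad v=\tfrac12bS(g+g').
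\end{equation}
Suppose that $g,g'$ solve \eqref{eqg} on $[t',t]$ and that $|Sg|,|Sg'|\leq M\leq1$ there. Expanding the conserved quantities $I_1,I_2$ around $u^0$ and using (iii), we get
\begin{equation}\label{Nbound}
\|\cN(g-g')(t)\|_2\lesssim\|\cN(g-g')(t')\|_2+M\sup_{[t',t]}\|g-g'\|_2 .
\end{equation}

\subsection*{Step 1. An approximate solution}
Fix an odd integer $n>20s$. For a small parameter $\eta>0$ put
\begin{equation*}
\delta=\frac1{n-1},\qquad T=\eta^{8\delta-1},\qquad \ell=\eta^{1+\delta},\qquad\lambda=\ell t^{1+\delta},\qquad\rho=\lambda+|y|,
\end{equation*}
where $|y|$ is the distance to $0$ in $\T$. We work on $t_0\leq t\leq T$, where $t_0$ is a large constant. Implied constants do not depend on $t_0$ or $\eta$, and $\eta$ is chosen last. The letter $L$ denotes a power of $|\log\eta|$ which may change from line to line. For small $\eta$,
\begin{equation}\label{param}
\eta\lambda^{\frac1n}=\frac\lambda t,\qquad \eta\rho^{\frac1n}\leq\frac\rho t,\qquad L\eta\leq t^{-1-\delta},\qquad L\eta^2t\leq\ell,\qquad L\lambda^{\frac12}\leq t^{-\delta}.
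\end{equation}

Let $G_0$ be odd, periodic, smooth away from $0$, and equal to $y^{1/n}$ on $[-1,1]$. Let $G$ solve
\begin{equation*}
G_t+ZGG_y=0,\qquad G(0)=\eta G_0,
\end{equation*}
and put $p=G_y$. Since $G_0'$ is bounded below and $\eta T\ll1$, the function $G$ is smooth and odd for $0<t\leq T$. For $|y|\leq\frac12$ it is given by $y=ZtG+(G/\eta)^n$. This is the time reversal of one of the flat self-similar solutions used in \cite{CGM,OP,Y2}.

Write $h\in\mathcal O(M\rho^\alpha)$ if $|\partial_y^jh|+t|\partial_t\partial_y^jh|\leq C_jM\rho^{\alpha-j}$ for all $j\geq0$. By self-similarity near $0$, and by smoothness elsewhere, there is a constant $A_0$ such that
\begin{equation}\label{Gb}
G\in\mathcal O(\eta\rho^{\frac1n}),\qquad p+A_0\eta\approx\eta\rho^{\frac1n-1},\qquad p(t,0)=\frac1{Zt}.
\end{equation}
For $-1<\alpha<0$ the operator $\Hi$ preserves $\mathcal O(M\rho^\alpha)$. To see this, split $h$ smoothly at distance $\rho/2$ from the point considered. The near part is estimated by scaling. The far part contributes at most $CM\int\rho'^\alpha(\rho+\rho')^{-1-j}\diff y'\lesssim M\rho^{\alpha-j}$ to the $j$-th derivative, where $\rho'=\rho(y')$. Hence the functions
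\begin{equation*}
G_1=G,\qquad G_2=\int_0^y\Hi p,\qquad P_1=Gp,\qquad P_2=-\Hi(G_2\Hi p)
\end{equation*}
satisfy $G_j\in\mathcal O(\eta\rho^{1/n})$ and $P_j\in\mathcal O(\eta^2\rho^{2/n-1})$. We record that
\begin{equation}\label{L2sym}
\|\eta\rho^{\frac1n-1}\|_2\lesssim\lambda^{\frac12}t^{-1}\leq\ell^{\frac12},\qquad\|\eta^2\rho^{\frac2n-1}\|_2\lesssim\lambda^{\frac32}t^{-2},\qquad\|P_j\|_1\lesssim\eta^2 .
\end{equation}
Set $b_0(t)=b(t,0)$ and
\begin{equation*}
V=b_0\big(e^{t\Hi}G-(e^{t\Hi}G)|_{y=0}\big)=ZG+\dot B_1G_1+\dot B_2G_2 .
\end{equation*}

The signs of three nonzero integers with sum zero add up to $\pm1$. So for $h,w$ of mean zero the left sides below are linear combinations of $\cos t$ and $\sin t$. Taking $t=0$ and $t=\pi/2$ gives
\begin{equation}\label{rot}
\begin{aligned}
e^{-t\Hi}\partial_y(e^{t\Hi}h)^2&=\cos t\;\partial_y(h^2)-\sin t\;\Hi\partial_y(\Hi h)^2,\\
\int e^{t\Hi}h\,(e^{t\Hi}w)^2&=\cos t\int hw^2+\sin t\int\Hi h\,(\Hi w)^2 .
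\end{aligned}
\end{equation}
The first identity yields
\begin{equation}\label{VP}
e^{-t\Hi}\big(Ve^{t\Hi}p\big)=(Z+\dot B_1)P_1+\dot B_2P_2 .
\end{equation}

We write $h^\gamma(y)=h(y-\gamma)$. Define the center $\gamma(t)$ and the approximate solution $\bar g$ by
\begin{equation*}
\dot\gamma=b_0\,(SG^\gamma)(\gamma),\quad\gamma(t_0)=0,\qquad\quad \bar g=(G-P)^\gamma,\quad P=B_1P_1+B_2P_2.
\end{equation*}
By (ii), $(S-e^{t\Hi})G^\gamma=O(L\eta)$ and $(S-e^{t\Hi})P^\gamma=O(L\eta^2)$ in every $C^j$. Therefore $|SG^\gamma|\lesssim L\eta$ and $|\gamma|\lesssim L\eta t$. Since $|b-b_0|\lesssim|y-\gamma|+|\gamma|$, we obtain
\begin{equation}\label{e0}
bSG^\gamma=\dot\gamma+V^\gamma+e_0,\qquad|e_0|\lesssim L\eta(|y-\gamma|+|\gamma|),\qquad|\partial_ye_0|\lesssim L\eta .
\end{equation}

We call a function $v$ \emph{admissible} if $|v|\lesssim L\eta$ and
\begin{equation*}
v=\dot\gamma+V^\gamma+e,\qquad |e|\lesssim t^{-1-\delta}\rho^\gamma,\qquad|e_y|\lesssim t^{-1-\delta}.
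\end{equation*}
In that case $|v_y|\lesssim1/t$ and $|v-\dot\gamma|\lesssim\rho^\gamma/t$, so that
\begin{equation}\label{Dt}
|(\partial_t+v\partial_y)h^\gamma|\lesssim t^{-1}M(\rho^\gamma)^\alpha\qquad\text{for } h\in\mathcal O(M\rho^\alpha).
\end{equation}
We call a smooth solution $g$ of \eqref{eqg} \emph{controlled} if
\begin{equation*}
\|S(g-\bar g)\|_\infty\leq2\ell,\qquad\|\partial_yS(g-\bar g)\|_\infty\leq2t^{-1-\delta}.
\end{equation*}
By \eqref{param} and \eqref{e0}, $bSG^\gamma$ and $bS\bar g$ are admissible, and so is $bSg$ when $g$ is controlled.

\subsection*{Step 2. Estimates in $L^2$}

\begin{lemma}\label{le:L2}
Let $v$ be admissible and let $w$ have mean zero. Then, with errors measured in $L^2$,
\begin{equation}\label{transp}
S^{-1}\partial_y(vSw)=e^{-t\Hi}\partial_y(ve^{t\Hi}w)+O(t^{-1-\delta}\|w\|_2)=vw_y+O(t^{-1}\|w\|_2).
\end{equation}
If moreover $w_t+S^{-1}\partial_y(vSw)=r$ on $[t',t]\subset[t_0,T]$, then
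\begin{equation*}
\|w(t)\|_2\lesssim\|w(t')\|_2+\int_{t'}^t\|r\|_2 .
\end{equation*}
\end{lemma}

\begin{proof}
By (ii), the first error in \eqref{transp} is at most $C(L\|v\|_\infty+L\|V_y\|_2+\|e_y\|_\infty)\|w\|_2$. This is acceptable by \eqref{param} and \eqref{L2sym}. The second equality follows from \eqref{Cal}.

Let $Q_1=\int p^\gamma w^2$ and $Q_2=\int(\Hi p)^\gamma(\Hi w)^2$, so that $|Q_j|\lesssim\|w\|_2^2/t$. Since $V_y=b_0e^{t\Hi}p$, we deduce from \eqref{transp} and \eqref{rot} that
\begin{equation*}
\frac{\diff}{\diff t}\|w\|_2^2=-(Z+\dot B_1)Q_1-\dot B_2Q_2+O\big(t^{-1-\delta}\|w\|_2^2+\|r\|_2\|w\|_2\big).
\end{equation*}
By \eqref{transp} and \eqref{Cal}, both $(\partial_t+v\partial_y)w$ and $(\partial_t+v\partial_y)\Hi w$ are $O(t^{-1}\|w\|_2+\|r\|_2)$ in $L^2$. With \eqref{Dt} this gives $|\dot Q_j|\lesssim t^{-2}\|w\|_2^2+\|r\|_2\|w\|_2$. Finally $-ZQ_1\leq ZA_0\eta\|w\|_2^2$ by \eqref{Gb}. Thus $Q=\|w\|_2^2+B_1Q_1+B_2Q_2$ is comparable to $\|w\|_2^2$ for large $t_0$, and $\dot Q\leq Ct^{-1-\delta}Q+C\|r\|_2Q^{1/2}$. Gronwall's lemma concludes the proof.
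\end{proof}

\begin{lemma}\label{le:res}
One has $\|\cM(\bar g)\|_2\lesssim\lambda^{3/2}t^{-3}+L\eta^2$.
\end{lemma}

\begin{proof}
By \eqref{L2sym} and \eqref{e0}, $\|e_0\,e^{t\Hi}p^\gamma\|_2\lesssim L\eta^2$. Hence, modulo $O(L\eta^2)$ in $L^2$,
\begin{equation*}
\tfrac12S^{-1}\partial_y\big(b(SG^\gamma)^2\big)\equiv e^{-t\Hi}\big(bSG^\gamma\cdot e^{t\Hi}p^\gamma\big)\equiv\dot\gamma p^\gamma+e^{-t\Hi}\big(Ve^{t\Hi}p\big)^\gamma .
\end{equation*}
Since $\partial_t(G^\gamma)=-ZP_1^\gamma-\dot\gamma p^\gamma$, identity \eqref{VP} gives $\cM(G^\gamma)\equiv\dot B_1P_1^\gamma+\dot B_2P_2^\gamma$. On the other hand, \eqref{diff}, \eqref{transp}, \eqref{Dt} and \eqref{L2sym} show that
\begin{equation*}
\cM(G^\gamma)-\cM(\bar g)=\dot B_1P_1^\gamma+\dot B_2P_2^\gamma+O(\lambda^{3/2}t^{-3}).\qedhere
\end{equation*}
\end{proof}

\subsection*{Step 3. Estimates of high derivatives}
We use a weight which follows the stretching of the characteristics. Let
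\begin{equation*}
m_0=\frac{\ell}{p+A_0\eta},\qquad W=B_1G_1+B_2G_2,\qquad m=\big(m_0\exp(W_y-W\partial_y\log m_0)\big)^\gamma .
\end{equation*}
The exponent is $O(1/t)$, and by \eqref{Gb} and \eqref{param}
\begin{equation}\label{m1}
m\approx\ell t\,(\rho^\gamma/\lambda)^{1-\frac1n},\qquad\ell t\lesssim m\lesssim\rho^\gamma,\qquad|\partial_y^jm|\leq C_jm(\rho^\gamma)^{-j}.
\end{equation}
Moreover $(\partial_t+ZG\partial_y)\log m_0=Zp^2/(p+A_0\eta)=Zp+O(\eta)$. Using \eqref{Dt} for the exponent, we find that for every admissible $v$
\begin{equation}\label{m2}
(\partial_t+v\partial_y)\log m=v_y+O(t^{-1-\delta}).
\end{equation}

\begin{lemma}\label{le:Hk}
There is $C_0$ such that the following holds for every $k\geq4$ and small $\eta$. If $g$ is controlled on $[t',t]$, $f=Sg$ and $\mathcal E=\|f_y\|_2+\|m^k\partial_y^{k+1}f\|_2$, then
\begin{equation*}
\mathcal E(t)\leq C_k\,t^{C_0}\big(\mathcal E(t')+\ell^{\frac12}\big).
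\end{equation*}
\end{lemma}

The point of the lemma is that $C_0$ does not depend on $k$.

\begin{proof}
Put $v=bf$, $q=f_y$, $z=\partial_y^kq$, $E_0=\|q\|_2$ and $E=\|m^kz\|_2$. We have $|f|\lesssim L\eta$ and $|q|\lesssim1/t$, and all derivatives of $\cR f$ are $O(\ell^{1/2})$. Differentiating \eqref{pull} once gives
\begin{equation}\label{E0}
\dot E_0\leq Ct^{-1}E_0+C\ell^{\frac12}.
\end{equation}
Differentiating it $k+1$ times gives
\begin{equation*}
z_t+vz_y+(k+2)v_yz=\Hi z+\partial_y^{k+1}\cR f+F,
\end{equation*}
where $F$ is a combination of terms $\partial^ib\,\partial^jf\,\partial^lf$ with $i+j+l=k+2$ and $j,l\leq k$. By \eqref{m2}, the terms containing $v$ contribute
\begin{equation*}
\int m^{2k}z^2\big(-3v_y+O(kt^{-1-\delta})\big)
\end{equation*}
to the derivative of $E^2$.

The term $\Hi z$ contributes $\int z[m^{2k},\Hi]z$. After $k$ integrations by parts in each variable, this is a quadratic form in $q$ with kernel
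\begin{equation*}
\frac1{2\pi}\,\partial_y^k\partial_{y'}^k\Big(\big(m^{2k}(y)-m^{2k}(y')\big)\cot\frac{y-y'}2\Big).
\end{equation*}
By \eqref{m1} the kernel is bounded by $C_k/(\rho^\gamma(y)+\rho^\gamma(y'))$. Indeed, one uses Taylor's formula if $|y-y'|\leq\rho^\gamma(y)/2$, and Leibniz's rule otherwise. By Hilbert's inequality the contribution is at most $C_kE_0^2$.

It remains to bound $F$. Since $m+|m_y|\lesssim1$, we can cover $\T$, with bounded overlap, by intervals on which $m$ is comparable to their length. The Gagliardo-Nirenberg inequalities on these intervals give, for any $h$ and $\vartheta>0$,
\begin{align*}
\|m^j\partial^jh\|_2&\leq\vartheta\|m^k\partial^kh\|_2+C_{k,\vartheta}\|h\|_2&&(j<k),\\
\|m^k\partial^jh\,\partial^lh\|_2&\leq C_k\|h\|_\infty\big(\|m^k\partial^kh\|_2+\|h\|_2\big)&&(j+l\leq k).
\end{align*}
The terms of $m^kF$ with an undifferentiated factor $f$ are therefore bounded in $L^2$ by $C_kt^{-1-\delta}(E+E_0)$. The other terms are bounded multiples of $m^k\partial^jq\,\partial^lq$ with $j,l<k$ and $j+l\leq k$. We split $q=\bar q+q'$ with $\bar q=e^{t\Hi}p^\gamma$, so that
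\begin{equation*}
\|m^j\partial^j\bar q\|_\infty\leq C_jt^{-1},\qquad\|m^j\partial^j\bar q\|_2\leq C_j\ell^{\frac12},\qquad\|q'\|_\infty\lesssim t^{-1-\delta}.
\end{equation*}
We apply the first inequality, with $\vartheta$ small depending on $k$, to the products containing $\bar q$. We apply the second to the remaining product. This gives
\begin{equation*}
\|m^kF\|_2\leq(t^{-1}+C_kt^{-1-\delta})E+C_k(E_0+\ell^{\frac12}).
\end{equation*}
Altogether
\begin{equation*}
\frac{\diff}{\diff t}E^2\leq(Ct^{-1}+C_kt^{-1-\delta})E^2+C_kt(E_0^2+\ell),
\end{equation*}
with $C$ independent of $k$. Together with \eqref{E0} this proves the lemma.
\end{proof}

From now on $k\geq\max(s,4)$ is fixed so large that
\begin{equation}\label{k}
(C_0+1)s\leq\tfrac12\delta(k+1).
\end{equation}

\subsection*{Step 4. An exact rarefaction wave}
Let $g^1$ be the solution of \eqref{eqg} with $g^1(t_0)=\bar g(t_0)$. Let $f^1=Sg^1$, and let $u^1$ be the corresponding solution of \eqref{BH}. We claim that on $[t_0,T]$
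\begin{equation}\label{boot1}
\|S(g^1-\bar g)\|_\infty\leq\ell,\qquad\|\partial_yS(g^1-\bar g)\|_\infty\leq t^{-1-\delta}.
\end{equation}
Assume this up to some time. Since $G$ is odd and $\gamma(t_0)=0$, we have $\cN g^1(t_0)=-\cN P(t_0)$, which is $O(L\eta^2)$ by (ii), (iii) and \eqref{L2sym}. By \eqref{Nbound} with $g'=0$, the bound $\|\cN g^1\|_2\lesssim L\eta^2$ persists. Lemmas \ref{le:L2} and \ref{le:res} then give
\begin{equation*}
\|g^1-\bar g\|_2\lesssim\ell^{\frac32}+L\eta^2t\lesssim\ell^{\frac32}t^{\frac12-2\delta},
\end{equation*}
because $\eta^2\ell^{-3/2}T^{1/2+2\delta}\leq\eta^{\delta/2}$. The norm $\mathcal E$ of $S\bar g$ is $O(\ell^{1/2})$ at all times, by \eqref{L2sym} and \eqref{m1}. So Lemma \ref{le:Hk} gives
\begin{equation}\label{high1}
\|f^1_y\|_2\lesssim\ell^{\frac12}t^{C_0},\qquad\|\partial_y^{k+1}f^1\|_2+\|\partial_y^{k+1}S\bar g\|_2\lesssim\ell^{\frac32}t^{C_0+1}(\ell t)^{-k-1}.
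\end{equation}
Interpolating and using \eqref{k}, we find
\begin{equation*}
\|\partial_y^jS(g^1-\bar g)\|_\infty\lesssim\ell^{1-j}t^{-j-\frac32\delta},\qquad j=0,1.
\end{equation*}
If $t_0$ is large this improves \eqref{boot1}. Hence $g^1$ exists on $[t_0,T]$ and satisfies \eqref{boot1} there. The same interpolation, together with the bounds on $G$ and $P$, shows that
\begin{equation}\label{small1}
\|f^1(T)\|_{H^s}\lesssim T^{-1}(\ell T)^{-s}=\eta^{1-8\delta-9s\delta}\longrightarrow0\qquad\text{as }\eta\to0.
\end{equation}
Also, by \eqref{high1}, $u^1$ satisfies \eqref{hypA} on each fixed bounded time interval, with $A$ independent of $\eta$.

We now locate a characteristic along which $u^1$ expands. In the variable $y$, the characteristics of $u^1$ are the integral curves of the admissible field $v=bf^1$. Let $\gamma+\zeta$ be the one with $\zeta(t_0)=0$. We have $V(t,0)=0$ and $|V_{yy}|\lesssim(t\lambda)^{-1}$. Since $\Hi p$ is odd, $V_y(t,0)=t^{-1}+\dot B_1/(Zt)$. As long as $|\zeta|\leq\ell t^{1+\delta/2}$, it follows that
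\begin{equation*}
\dot\zeta=\Big(\frac1t+\frac{\dot B_1}{Zt}+O(t^{-1-\frac\delta2})\Big)\zeta+O(\ell).
\end{equation*}
The function $\dot B_1/t$ has a bounded primitive, so $|\zeta|\lesssim\ell t\log t$. If $t_0$ is large, the assumed bound on $\zeta$ therefore holds up to time $T$. We now fix $t_0$.

Along this curve $m\approx\ell t$ by \eqref{m1}. Let $x_*(t)$ denote the same curve in the variable $x$. By \eqref{m2} and $Y_y\approx1$,
\begin{equation}\label{stretch}
\exp\int_{t'}^tu^1_x(t'',x_*(t''))\,\diff t''\approx\frac t{t'},\qquad t,t'\in[t_0,T].
\end{equation}

\subsection*{Step 5. Adding the wave train}
Let $t_1$ be a large constant and $\sigma=t_1^{-3/2}$. In the notation of Theorem \ref{th:break}, \eqref{stretch} says that $\Theta\approx t/t_1$. So \eqref{hypB} holds if $t_1$ is large. Let $N$ and $\theta$ be given by that theorem; they do not depend on $\eta$. Put $d=\eta^\delta\ell$, so that $d\leq\theta\ell$ for small $\eta$. Let $u^2$ be the solution of \eqref{BH} with
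\begin{equation*}
u^2(t_1)=u^1(t_1)+h_{\sigma,N,d}(\cdot-x_*(t_1)),
\end{equation*}
and let $f^2=Sg^2$ be the pull-back of $u^2-u^0$. We claim that $u^2$ exists on $[t_1,T]$ and satisfies
\begin{equation}\label{boot2}
\|f^2-f^1\|_\infty\leq\ell,\qquad\|\partial_y(f^2-f^1)\|_\infty\leq t^{-1-\delta}.
\end{equation}

At $t=t_1$ these inequalities are strict. Assume that they hold up to some time, so that $g^2$ is controlled. Let $C_*$ denote constants which may depend on $t_1$ and $N$. By (iii),
\begin{equation*}
\|\cN(g^2-g^1)(t_1)\|_2\lesssim\|h_{\sigma,N,d}\|_{H^{-1}}\leq C_*d^{\frac52}.
\end{equation*}
Since $dT\leq1$ and $L\eta T\to0$, Lemma \ref{le:L2} and \eqref{Nbound} give $\|f^2-f^1\|_2\leq C_*d^{3/2}$. At time $t_1$ we have $m\leq C_*(\ell+|x-x_*|)$, so the norm $\mathcal E$ of $f^2(t_1)$ is at most $C_*\ell^kd^{1/2-k}$. By Lemma \ref{le:Hk} and \eqref{high1},
\begin{equation*}
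\|\partial_y^{k+1}(f^2-f^1)\|_2\leq C_*d^{\frac32}t^{C_0+1}(dt)^{-k-1}.
\end{equation*}
Interpolation yields
\begin{align}
\|\partial_y^j(f^2-f^1)\|_2&\leq C_*d^{\frac32}t^{\frac\delta2}(dt)^{-j},&&0\leq j\leq s,\label{int1}\\
\|\partial_y^j(f^2-f^1)\|_\infty&\leq C_*d^{1-j}t^{-j-\frac12+\frac\delta2},&&j=0,1.\label{int2}
\end{align}
For small $\eta$, \eqref{int2} improves the first inequality in \eqref{boot2}. It improves the second for $t\geq t_2$, where $t_2$ is a constant independent of $\eta$.

On $[t_1,t_2]$ we need a bound which is uniform in $N$. We show that there
\begin{equation}\label{middle}
\|\partial_x(u^2-u^1)\|_\infty\leq C\sigma\Theta^{-2}+o(1)\qquad\text{as }\eta\to0,
\end{equation}
with $C$ independent of $t_1$ and $N$. Since $\sigma\Theta^{-2}\lesssim t_1^{1/2}t^{-2}\leq t^{-3/2}$, this improves \eqref{boot2} if $t_1$ was taken large, and so proves the claim.

To prove \eqref{middle}, consider the model problem
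\begin{equation*}
h_t+\Theta^{-2}hh_z=\Hi h,\qquad h(t_1)=h_{\sigma,N,d}.
\end{equation*}
The quantity $M=\sum_l|\hat h_l|e^{r(t)|l|}$ satisfies $\dot M\leq(\dot r+\Theta^{-2}M)\sum_l|l||\hat h_l|e^{r|l|}$, and so does its analogue for the Galerkin approximations. Take $r(t_1)=d$. Then $M(t_1)\leq C\sigma d$ uniformly in $N$, by \eqref{train}. Take $\dot r=-\Theta^{-2}M(t_1)$. Since $\sigma\int_{t_1}^{t_2}\Theta^{-2}\lesssim t_1^{-1/2}$, we have $r\geq d/2$. Thus $h$ exists on $[t_1,t_2]$, and
\begin{equation}\label{hb}
\|h\|_\infty\leq C\sigma d,\qquad\|h_z\|_\infty\leq C\sigma .
\end{equation}

For the rest of this step, implied constants may depend on $t_1,t_2,N$. Energy estimates based on \eqref{hb} give
\begin{equation}\label{hb2}
\|\partial_z^jh\|_2\lesssim d^{\frac32-j}\quad(-1\leq j\leq2),\qquad\|(e^{iz}-1)h\|_2\lesssim d^{\frac52}.
\end{equation}
For the last one, note that $\|[e^{iz},\Hi]h\|_2\lesssim|\hat h_{-1}|\lesssim\|\partial_z^{-1}h\|_2$.

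Let $Y^1(t,z)$ be the characteristic of $u^1$ with $Y^1(t_1,z)=x_*(t_1)+z$. Then $Y^1_z\approx1$, $Y^1_z(t,0)=\Theta$, and $|\partial_z^jY^1|\lesssim\ell^{1-j}$ for $j=2,3$. So $\varphi=(Y_z^1)^{-2}-\Theta^{-2}$ satisfies $|\varphi|\lesssim|z|/\ell$ and $|\partial_z^j\varphi|\lesssim\ell^{-j}$ for $j\leq2$. Let $\cR^1$ and $\Lambda^1$ be given by \eqref{R} for $Y^1$. Taylor's formula shows that $|\partial_z\partial_{z'}\Lambda^1|\lesssim\min(\ell^{-2},|z-z'|^{-2})$. Hence $\|\cR^1h\|_2\lesssim\ell^{-1}\|\partial_z^{-1}h\|_2$, and by \eqref{hb} and \eqref{hb2}
\begin{equation*}
\|\tfrac12\partial_z(\varphi h^2)-\cR^1h\|_2\lesssim d^{\frac52}/\ell .
\end{equation*}

Let $w$ be the function whose pull-back by $Y^1$ is $h$. By the computation leading to \eqref{pull}, $u^1+w$ solves \eqref{BH} up to an error $O(d^{5/2}/\ell)$ in $L^2$. Its slope is bounded. The $L^2$ energy estimate gives $\|u^2-u^1-w\|_2\lesssim d^{5/2}/\ell$. We also have $\|\varphi h\|_2\lesssim d^{5/2}/\ell$. The second derivatives of these two functions are $O(d^{-1/2})$ in $L^2$, by \eqref{int1} and \eqref{hb2}. By interpolation their first derivatives are $O((d/\ell)^{1/4})$ in $L^\infty$. Since
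\begin{equation*}
w_x\circ Y^1=\Theta^{-2}h_z+\partial_z(\varphi h)+O(d/\ell),
\end{equation*}
estimate \eqref{middle} follows from \eqref{hb}.

\subsection*{Step 6. Conclusion}
Since $dT=\eta^{10\delta}$ and $20s\delta\leq1$, estimates \eqref{small1} and \eqref{int1} show that $\|u^2(T)-u^0(T)\|_{H^s}\to0$ as $\eta\to0$. Fix $\eta$ so small that $\phi(x)=u^2(T,-x)$ satisfies $\|\phi\|_{H^s}<\varepsilon$.

The solution with datum $\phi$ is $u^2(T-t,-x)$ for $0\leq t\leq T-t_1$. Let $\tilde u$ be a solution whose datum has the same mean as $\phi$ and is close enough to $\phi$ in $H^2$. By continuous dependence it exists up to time $T-t_1$, and $u(t,x)=\tilde u(T-t,-x)$ satisfies \eqref{hypC}. By Theorem \ref{th:break}, the lifespan of $\tilde u$ is at most $T-t_0$. By Lemma \ref{le:bounded} in the Appendix, $\tilde u$ breaks. Finally, adding a constant to the datum does not affect breaking. This removes the restriction on the mean and allows us to subtract from $\phi$ its own mean. Theorem \ref{th:main} is proved. \qed

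\section{Proof of Theorem \ref{th:per}}\label{sec4}

Let $\omega=1-2\kappa$ and $\epsilon=\sqrt\kappa$. We look for the characteristics in the form
\begin{equation*}
Y(t,y)=X(\omega t,y-\kappa t),\qquad X(\tau,\xi)=\xi+\chi(\tau,\xi),
\end{equation*}
where $\chi$ is odd on $\T^2$. Parity always refers to $(\tau,\xi)\mapsto(-\tau,-\xi)$. ``Mean zero'' refers to the mean in $\xi$, and $\langle\cdot\rangle$ is the average over $\T^2$. The coefficient of $e^{i(k\xi-n\tau)}$ in $f$ is denoted by $f_{n,k}$. Put
\begin{equation*}
\cD=\omega\partial_\tau-\kappa\partial_\xi,\qquad J=X_\xi,\qquad\cL=\cD-\Hi-\cR,
\end{equation*}
where $\cR$ is given by \eqref{R} for $X(\tau,\cdot)$. Define $U$ by $U(\tau,X)=\cD X$. Then $u^0(t,x)=U(\omega t,x)$ solves \eqref{BH} if and only if
\begin{equation*}
\cF(\chi):=(\omega U_\tau+UU_x-\Hi U)\circ X=\cD^2\chi-J^{-1}(\Hi+\cR)(J\cD\chi)
\end{equation*}
vanishes. A variation $h$ of $\chi$ produces a variation of $U$ whose pull-back is $J^2\cD(h/J)$. Consequently
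\begin{equation}\label{dF}
\cF'(\chi)h=J^{-1}\cL\big(J^2\cD(h/J)\big)+J^{-1}h\,\partial_\xi\cF(\chi).
\end{equation}
The pull-backs of $U_x$ and $U_\tau$ are $\cD J$ and $J\cD\chi_\tau-\chi_\tau\cD J$. We denote by $F_1$ and $F_2$ those of $-U_x-2U_\tau$ and $U_x+U_\tau$. They are odd and have mean zero. If $\cF(\chi)=0$, then $\cL F_j=0$.

Our starting point is the following formal solution, which is constructed in the Appendix.

\begin{lemma}\label{le:formal}
There is an odd formal power series $\chi=-2\epsilon\sin(\xi-\tau)+O(\epsilon^2)$ in $\epsilon$, whose coefficients are real trigonometric polynomials, such that $\cF(\chi)=0$ and the following holds in the sense of such series.
\begin{enumerate}
\item[(a)] $(J^{-2})_{1,2}=\sqrt{8/3}\,\epsilon^3+O(\epsilon^4)$.
\item[(b)] Up to $O(\epsilon^3)$, the operator $i\cR$ maps $e^{\mp i\xi}$ to $\pm\kappa e^{\pm i(\xi-2\tau)}$ and annihilates $e^{il\xi}$ for $|l|\geq2$.
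\item[(c)] There are scalar series $a_1,a_2$, of exact orders $\epsilon$ and $\epsilon^3$, and even series $g_1,g_2$ of mean zero, such that
\begin{gather*}
f_j:=F_j/a_j=-2\sin(j\xi-\tau)+O(\epsilon),\qquad g_j=2\cos(j\xi-\tau)+O(\epsilon),\\
\cL g_j=E_{j1}f_1+E_{j2}f_2 .
\end{gather*}
The constant matrix $E$ is $O(\epsilon^2)$, and $\det E$ has exact order $\epsilon^8$.
\item[(d)] There is an even series $f_*$ with $\cL f_*=0$ and $\langle J^{-2}f_*\rangle\neq0$.
\end{enumerate}
\end{lemma}

We turn this into a true solution by Newton's method with an approximate inverse, as in \cite{Z}. We then reduce the linearized equation to constant coefficients by a standard KAM iteration, compare \cite{BBM}.

\subsection*{Step 1. Norms}
Let $\kappa_0$ be small. Let $\mathcal K_0$ be the set of $\kappa\in[\kappa_0,2\kappa_0]$ such that
\begin{equation}\label{dioph}
|n\omega+k\kappa|\geq\kappa_0|k|^{-4}\qquad\text{for all } n\in\Z,\ k\neq0 .
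\end{equation}
This can fail only if $1\leq|n|\lesssim\kappa_0|k|$, so the complement of $\mathcal K_0$ in $[\kappa_0,2\kappa_0]$ has measure $O(\kappa_0^2)$. All Fourier coefficients are regarded as functions of $\kappa\in\mathcal K_0$, with the algebra norm $|\cdot|_*=\sup|\cdot|+\kappa_0\operatorname{Lip}(\cdot)$. In estimates we do not distinguish $\epsilon$ from $\sqrt{\kappa_0}$. Put
\begin{equation*}
|f|_r=\sum_{n,k}|f_{n,k}|_*\,e^{r(|n|+|k|)}.
\end{equation*}
We use the analogous norm for kernels, which are functions of $(\tau,\xi,\xi')$. We write $|f|_{r,2}$ when derivatives up to order two are included.

With $\Delta=\frac12(\chi(\xi)-\chi(\xi'))$ we have $\Lambda=\log(\cos\Delta+\cot\frac{\xi-\xi'}2\sin\Delta)$. The function $\cot\frac{\xi-\xi'}2\,(e^{ik\xi}-e^{ik\xi'})$ has norm $2|k|e^{r|k|}$. It follows that $\cF(\chi)$ and the kernel of $\cR$, measured in $|\cdot|_r$, are bounded analytic functions of $\chi$ on a fixed small ball for $|\cdot|_{r,2}$.

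We truncate all the series of Lemma \ref{le:formal} at a large order $K$, and call $\chi^0$ the truncation of $\chi$. Below, exponents denoted by $C$ do not depend on $K$, and $\kappa_0$ is small in terms of $K$.

\subsection*{Step 2. Inversion of $\cL$}
Let $1\leq r\leq2$, $0<\varrho\leq\frac12$, and let $\chi$ be odd with $|\chi-\chi^0|_{r,2}\leq\epsilon^{K/2}$. We claim that for odd $h$ of mean zero, $\cL f=h$ has a unique even analytic solution of mean zero, and that
\begin{equation}\label{inv}
|f|_{r-\varrho}\leq(\epsilon\varrho)^{-C}|h|_r .
\end{equation}

An even real function of mean zero is determined by its real coefficients $f_{n,k}$, $k\geq1$, and $i\cL$ acts on these as a real matrix. The part $i(\cD-\Hi)$ is diagonal, with entries
\begin{equation*}
n\omega+k\kappa-1=(n-1)\omega+(k-2)\kappa .
\end{equation*}
Let $M_0$ be this diagonal matrix, with the entry at $(1,1)$ replaced by $-2\kappa$ and the entry at $(1,2)$ replaced by $\kappa$. By \eqref{dioph}, the entries of $M_0^{-1}$ are $O(\kappa_0^{-1}k^9)$ in the norm $|\cdot|_*$. Let $e$ be the basis vector of index $(1,2)$, and set $Mf=i\cL f+\kappa f_{1,2}\,e$.

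By (b), the leading part of $i\cR f$ has coefficient $\kappa f_{2-n,1}$ at the index $(n,1)$. For $n=1$ this has been included in $M_0$. For $n\neq1$ it involves only entries of $M_0$ of size $\gtrsim1$. The rest of $\cR$ has a kernel of norm $O(\epsilon^3)$, whose exponential decay absorbs the factor $k^9$. Therefore $(M-M_0)M_0^{-1}=O(\epsilon)$ as an operator for $|\cdot|_r$, and $M^{-1}=M_0^{-1}(I+O(\epsilon))$.

Define $\varphi(h)=\kappa(M^{-1}h)_{1,2}=h_{1,2}+O(\epsilon|h|_r)$ and $\varsigma=1-\varphi(e)$. For every $g$ we have
\begin{equation*}
\varphi(i\cL g)=\kappa\varsigma g_{1,2}.
\end{equation*}
Take $g=E_{11}g_2-E_{21}g_1$. By (c), $\cL g=(\det E)f_2+O(\epsilon^{K/2})$, and hence $|\varsigma|\gtrsim\epsilon^4$. It follows that $i\cL$ is invertible, with inverse $h\mapsto M^{-1}(h+\varsigma^{-1}\varphi(h)e)$. This proves \eqref{inv}.

If $h$ is odd but does not have mean zero, we first solve for the mean of $f$, using that the mean of $\cL f$ is $\omega\partial_\tau$ of the mean of $f$. We then apply \eqref{inv} to the remainder. With this right inverse we correct the truncation of $f_*$ by $O(\epsilon^{K/2}(\epsilon\varrho)^{-C})$ to an exact even element of $\ker\cL$. By (d), its weighted average still satisfies $|\langle J^{-2}f_*\rangle|\geq\epsilon^C$. Subtracting a multiple of it, we obtain for every odd $h$ an even solution of $\cL f=h$ which satisfies \eqref{inv} and $\langle J^{-2}f\rangle=0$.

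\subsection*{Step 3. Newton's method}
Given $\chi^j$, solve $\cL f=-J\cF(\chi^j)$ as in Step 2 and set $\chi^{j+1}=\chi^j+J\cD^{-1}(J^{-2}f)$. This is well defined by \eqref{dioph}, and it is odd. Let $r_j=1+2^{-j}$ and $e_j=|\cF(\chi^j)|_{r_j}$. By \eqref{dF}, \eqref{inv} and Taylor's formula,
\begin{equation*}
|\chi^{j+1}-\chi^j|_{r_{j+1},2}\leq(2^j/\epsilon)^Ce_j,\qquad e_{j+1}\leq(2^j/\epsilon)^Ce_j^2,\qquad e_0\lesssim\epsilon^K.
\end{equation*}
If $K$ is large, the iterates stay in the ball of Step 2. They converge to an odd solution of $\cF(\chi)=0$ with $|\chi-\chi^0|_{1,2}\leq\epsilon^{K-C}$. This gives $u^0$ and $Y$ with the stated bounds.

We have
\begin{equation*}
b(t,0)=\sum_{n,k}(J^{-2})_{n,k}\,e^{-i(n\omega+k\kappa)t},
\end{equation*}
with real, exponentially decaying coefficients. The frequency $n\omega+k\kappa$ equals $\pm1$ for $(n,k)=\pm(1,2)$. For the other indices, \eqref{dioph} bounds its distance to $\pm1$ from below. Thus (i) holds with $Z=(J^{-2})_{1,2}$, which is positive by (a).

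\subsection*{Step 4. Reduction of the linearized equation}
We keep the truncated $a_j$ and $E$. We redefine $f_j=F_j/a_j$ using the exact solution, and $g_j=\cL^{-1}(E_{j1}f_1+E_{j2}f_2)$. By \eqref{inv}, the expansions in (c) remain valid in the norm $|\cdot|_{1/2}$, and the identities are now exact.

In the variable $\xi$ the linearized equation is $f_t=(\kappa\partial_\xi+\Hi+\cR(\omega t))f$. On functions of mean zero, define $\Phi_0(\tau)=I+O(\epsilon)$ by
\begin{equation*}
2\cos j\xi\mapsto e^{-\tau\Hi}g_j,\quad-2\sin j\xi\mapsto e^{-\tau\Hi}f_j\quad(j=1,2),\qquad e^{il\xi}\mapsto e^{il\xi}\quad(|l|\geq3).
\end{equation*}
The substitution $f=e^{\omega t\Hi}\Phi_0(\omega t)z$ gives
\begin{equation*}
z_t=\big(\cN+i\mu^0+Q_0(\omega t)\big)z.
\end{equation*}
Here $\cN\cos j\xi=E_{j1}\sin\xi+E_{j2}\sin2\xi$ for $j=1,2$, and $\cN$ annihilates all other cosines and all sines. The multiplier $\mu^0$ equals $\kappa(l-2\sgn l)$ for $|l|\geq3$ and $0$ for $|l|\leq2$. The operator $Q_0$ vanishes on the modes $|l|\leq2$, and $|Q_0|_{1/2}\lesssim\epsilon^3$ by (b).

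Suppose that we have reached $A_j+Q_j$, where $A_j=\cN+i\mu^j$ and $Q_j$ vanishes on the modes $|l|\leq2$. Let $\bar Q_j$ be the $\tau$-average of the diagonal of $Q_j$. We solve
\begin{equation*}
\omega\partial_\tau\Psi_j-[A_j,\Psi_j]=Q_j-\bar Q_j
\end{equation*}
with $\Psi_j$ vanishing on the same modes, so that $\Psi_j\cN=0$. This requires inverting $i\Delta-\cN$, where
\begin{equation*}
\Delta=\mu_l^j-\mu_k^j-n\omega,\qquad|l|\geq3,\quad(k,n)\neq(l,0).
\end{equation*}
The inverse is $(i\Delta)^{-1}+(i\Delta)^{-2}\cN$. We keep only those $\kappa$ for which all these divisors satisfy
\begin{equation}\label{melnikov}
|\Delta|\geq\kappa_02^{-j}(|k|+|l|)^{-4}.
\end{equation}
Then $|\Delta^{-1}|_*\lesssim\kappa_0^{-1}4^j(|n|+|k|+|l|)^9$, and we recall that $\cN=O(\kappa_0)$. The substitution $z\to(I+\Psi_j)z$ leads to
\begin{equation*}
i\mu^{j+1}=i\mu^j+\bar Q_j,\qquad Q_{j+1}=(I+\Psi_j)^{-1}(Q_j\Psi_j-\Psi_j\bar Q_j).
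\end{equation*}
With $r_j=\frac14(1+2^{-j})$ and $q_j=|Q_j|_{r_j}/\kappa_0$ we get
\begin{equation*}
|\Psi_j|_{r_{j+1}}\leq C^{j+1}q_j,\qquad q_{j+1}\leq C^{j+1}q_j^2,\qquad q_0\lesssim\epsilon .
\end{equation*}
So the scheme converges, and $|\mu^j_l-\mu^0_l|_*\lesssim\epsilon^3e^{-|l|/2}$. All the operators preserve real functions. By parity $\Phi_0$, $i\cN$ and $iQ_0$ have real Fourier coefficients, and this property passes to $\Psi_j$ and $iQ_j$. Hence each $\mu^j_l$ is real.

Condition \eqref{melnikov} can fail only if $k\neq l$ and $1\leq|n|\lesssim\kappa_0(|k|+|l|)$. In that case $\Delta/\omega+n$ is a nonzero integer multiple of $\kappa/\omega$, plus a function with Lipschitz constant $O(\epsilon)$. So each triple $(n,k,l)$ excludes a set of measure $O(\kappa_02^{-j}(|k|+|l|)^{-4})$. The sum over $j,n,k,l$ is $O(\kappa_0^2)$. A set of parameters of positive measure therefore survives. On this set the limit $\mu_l/\omega$ is strictly monotone in $\kappa$ for $|l|\geq3$. After removing countably many points, we have $\mu_l\notin\omega\Z$ for $|l|\geq3$.

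Let $\Phi=\Phi_0(I+\Psi_0)(I+\Psi_1)\cdots$ and
\begin{equation*}
S(t)=e^{-\kappa t\partial_y}e^{\omega t\Hi}\,\Phi(\omega t)\,e^{it\mu}.
\end{equation*}
The operators $\Phi^{\pm1}-I$ have analytic kernels. On the modes $|l|\geq3$ we have $e^{-\kappa t\partial_y}e^{\omega t\Hi}e^{it\mu^0}=e^{t\Hi}$. Finally $|e^{it(\mu_l-\mu_l^0)}-1|\leq\min(2,C|t|e^{-|l|/2})$. This proves (ii).

The two functionals $w\mapsto I_j'(u^0(t))w$ are constant along solutions of the linearized equation. In the final variable $z$ they are periodic in time, and they are constant along $e^{it\mu}(I+t\cN)g$. Since $\mu_l\notin\omega\Z$, they vanish on the modes $|l|\geq3$. They also vanish on the range of $\cN$, which is spanned by $\sin\xi$ and $\sin2\xi$ because $\det E\neq0$. Thus they are fixed linear forms in the coefficients of $\cos\xi$ and $\cos2\xi$ in $g$. They are independent: the $x$-derivatives of their gradients are $u^0_x$ and $-u^0_t$, and $f_1,f_2$ are independent. This proves (iii). \qed

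\section{Proof of Theorem \ref{th:break}}\label{sec5}

Suppose that such a solution $u$ exists. Unless they are called absolute, constants may depend on $\sigma$, $A$ and $t_1-t_0$. We write $o(1)$ for a quantity which can be made arbitrarily small, uniformly in $t$, by taking first $N$ large and then $\theta$ small.

\subsection*{Step 1. Rescaling}
The difference $w=u-u^1$ and a suitable periodic primitive $\Psi$ of it satisfy
\begin{equation*}
w_t+(u^1w)_x+ww_x=\Hi w,\qquad\Psi_t+u^1\Psi_x+\tfrac12w^2=\Hi\Psi ,
\end{equation*}
with $\Psi(t_1)$ of mean zero. For even $p$, the $L^p$ energy estimates and \eqref{hypC} give
\begin{equation}\label{Lp}
\|w\|_p\leq C_p\,d(Nd)^{\frac1p},\qquad\|\Psi\|_p\leq C_p\,d^2(Nd)^{\frac1p}\qquad\text{on }[t_0,t_1].
\end{equation}
No bound on $w_x$ is used here or below. Let $x=x_*+d\,\Theta z$ and define
\begin{equation*}
\mathsf w=\frac{\Theta}{\sigma d}\,w,\qquad\mathsf p=\frac{\Psi}{\sigma d^2},\qquad\mathsf k=\frac\Theta{\sigma d}\big(u^1-\dot x_*-d\,\dot\Theta z\big),\qquad\mathsf b=\sigma\Theta^{-2}.
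\end{equation*}
Then $\mathsf w=\mathsf p_z$ and
\begin{equation}\label{eqw}
\mathsf w_t+\mathsf b\,\partial_z\big(\tfrac12\mathsf w^2+\mathsf k\mathsf w\big)=\Hi\mathsf w,
\end{equation}
where $\Hi$ now acts on the circle of length $2\pi/(d\Theta)$. On this circle we use the norms $\|g\|_{(p)}=(N^{-1}\int|g|^p\,\diff z)^{1/p}$. By \eqref{Lp}, $\mathsf w$ and $\mathsf p$ are bounded in these norms for $2\leq p<\infty$.

By \eqref{hypA} and interpolation, $\|\partial_x^2\Hi u^1\|_\infty\lesssim1/\ell$. Also $\ddot x_*=\Hi u^1(x_*)$ and $\ddot\Theta=\Theta\,\Hi u^1_x(x_*)$. So Taylor's formula gives
\begin{equation*}
|\mathsf k|+|\mathsf k_z|+|\mathsf k_t+\mathsf b\mathsf k\mathsf k_z|\lesssim N^2d/\ell=o(1)\qquad\text{for }|z|\leq N+4\pi .
\end{equation*}
In this region $\mathsf u=\mathsf w+\mathsf k$ therefore satisfies
\begin{equation}\label{equ}
\mathsf u_t+\mathsf b\,\mathsf u\mathsf u_z=\Hi\mathsf w+o(1).
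\end{equation}
Fix a smooth $\varphi_0$ supported in $[-1,1]$ with $0\leq\varphi_0\leq1=\varphi_0(0)$, and let $\varphi=\varphi_0(z/N)$. By \eqref{Cal},
\begin{equation}\label{comm}
\|[\varphi,\Hi]\mathsf w\|_{(p)}\leq C_p/N,\qquad2\leq p<\infty,
\end{equation}
and the same holds for the translates of $\mathsf w$. From \eqref{eqw} and \eqref{comm} we get $\frac{\diff}{\diff t}\|\varphi\mathsf w\|_{(2)}^2=o(1)$. On the support of $\varphi$ we have $\mathsf w(t_1)=-\psi(z/N)\sin z+o(1)$. Hence there is an absolute constant $c_0>0$ such that
\begin{equation}\label{mass}
\|\varphi\mathsf w(t)\|_{(2)}\geq c_0\qquad\text{on }[t_0,t_1].
\end{equation}

\subsection*{Step 2. The wave train stays almost periodic}
We combine Kruzhkov's $L^1$ estimate \cite{Kru} with Yudovich's argument \cite{Yud}; compare the uniqueness result for periodic solutions in \cite{BN}. Let $\Delta g(z)=g(z)-g(z-2\pi)$ and $D(t)=\|\varphi\Delta\mathsf u\|_{(1)}$. By \eqref{equ},
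\begin{equation*}
\Big|\,\partial_t|\Delta\mathsf u|+\tfrac12\mathsf b\,\partial_z\big(|\Delta\mathsf u|\,(2\mathsf u-\Delta\mathsf u)\big)\Big|\leq|\Hi\Delta\mathsf w|+o(1).
\end{equation*}
Let $q\geq2$ and $q'=q/(q-1)$. We integrate against $\varphi/N$ and use \eqref{comm}, H\"older's inequality and Riesz's bound. Interpolating between $L^1$ and $L^2$, we find
\begin{equation*}
|\dot D|\leq2\|\Hi(\varphi\Delta\mathsf w)\|_{(q')}+o(1)\leq Cq\,(D+\iota)^{1-\frac2q}+\iota,
\end{equation*}
where $\iota=o(1)$ is positive and independent of $t$ and $q$. As long as $D+\iota\leq e^{-2}$, we may take $q=|\log(D+\iota)|$. This gives $|\dot D|\leq C(D+\iota)|\log(D+\iota)|$. Since $D(t_1)=o(1)$, we conclude that $D=o(1)$ on $[t_0,t_1]$. By interpolation, $\|\varphi\Delta\mathsf w\|_{(2)}=o(1)$.

Let $\bar g(z)=\frac1{2\pi}\int_0^{2\pi}g(z-r)\,\diff r$. Then $\partial_z\bar{\mathsf w}=\Delta\mathsf w/2\pi$ and
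\begin{equation*}
\|\varphi\bar{\mathsf w}\|_{(2)}^2=-N^{-1}\int\bar{\mathsf p}\,\partial_z(\varphi^2\bar{\mathsf w})=o(1).
\end{equation*}

\subsection*{Step 3. An interaction functional}
We use a functional of the type that appears in compensated compactness, see \cite{GP}. Let
\begin{equation*}
\mathcal Ig(z)=\int_0^{2\pi}\Big(1-\frac r{2\pi}\Big)g(z-r)\,\diff r,\qquad\mathcal V(t)=N^{-1}\int\varphi^4\,\mathsf w^2\,\mathcal I\mathsf w,
\end{equation*}
so that $\partial_z\mathcal Ig=g-\bar g$. Since $u$ is $C^1$, we may multiply \eqref{eqw} by $\mathsf w$ without any entropy production. The terms containing $\mathsf k$ or $\varphi'$ are $o(1)$, and we obtain
\begin{align*}
\dot{\mathcal V}={}&\frac{\mathsf b}N\int\varphi^4\Big(\frac16\mathsf w^4-\frac23\mathsf w^3\bar{\mathsf w}+\frac12\mathsf w^2\,\overline{\mathsf w^2}\Big)\\
&+\frac1N\int\varphi^4\big(2\mathsf w\,\Hi\mathsf w\;\mathcal I\mathsf w+\mathsf w^2\,\mathcal I\Hi\mathsf w\big)+o(1).
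\end{align*}
The term with $\bar{\mathsf w}$ is $o(1)$ by Step 2, and the term with $\overline{\mathsf w^2}$ is nonnegative. Let $Q=\|\varphi\mathsf w\|_{(4)}$. Multiplication by $\varphi$ commutes with $\mathcal I$ and $\Hi$ up to errors $o(1)$, by \eqref{comm}. So on $[t_0,t_0+1]$, by \eqref{hypB} and \eqref{mass},
\begin{equation*}
\dot{\mathcal V}\geq\frac\Gamma6Q^4-CQ^3-o(1),\qquad|\mathcal V|\leq CQ^3+o(1),\qquad Q\geq c_0/2,
\end{equation*}
with an absolute constant $C$. If $\Gamma$ is large, it follows that $\dot{\mathcal V}\geq c\,\Gamma(1+|\mathcal V|)^{4/3}$ with an absolute $c>0$. Integrating over $[t_0,t_0+1]$ gives
\begin{equation*}
c\,\Gamma\leq\int_\R(1+|r|)^{-\frac43}\,\diff r=6 .
\end{equation*}
This is false for a large absolute constant $\Gamma$. \qed

\section{Final remarks}

Theorem \ref{th:main} settles the question of small data global regularity for \eqref{BH} on the circle, but it gives no useful upper bound for the lifespan. The computations in \cite{BH} suggest that some data of size $\varepsilon$ break after a time of order $\varepsilon^{-2}$. We do not prove this.

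The argument does not cover the line, because it starts from a small solution which does not spread out. Nor does it cover the Whitham equation or the fractional KdV equations with $m(k)=|k|^\alpha$, $-1<\alpha<0$. There the linear frequency is unbounded, whereas the resonance in Theorem \ref{th:per}(i) relies on all short waves having the same frequency.

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{le:formal}]
We first construct a family with two parameters $a,\beta$, without imposing $\omega+2\kappa=1$. Call a formal series \emph{graded} if its coefficient of $e^{i(kx-n\tau)}$ is $a^{|n|}\beta^{|k-n|}$ times a power series in $(a^2,\beta^2)$. Graded series form an algebra which is stable under differentiation. Each of their terms in $(a,\beta)$ is a trigonometric polynomial.

\smallskip
\emph{The solution.} We solve $\omega U_\tau+UU_x=\Hi U$ with $U=-c+V$, where $V$ is even, graded and of mean zero. The equation reads
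\begin{equation*}
(n\omega+kc-\sgn k)V_{n,k}=\tfrac k2(V^2)_{n,k}.
\end{equation*}
Put $\omega=1+a^2\omega'$ and $c=a^2c'$. For $k\geq1$ put $V_{1,k}=av_k$ and $v_k=\beta^{k-1}z_k$, with $z_1=z_2=1$. The equations with $n\neq\sgn k$ determine the other coefficients by iteration. In particular, up to $O(a^4)$,
\begin{equation*}
V_{2,k}=\frac k2a^2\sum_{i+j=k}v_iv_j,\qquad V_{0,k}=-|k|a^2\sum_{i-l=k}v_iv_l .
\end{equation*}
For positive integers with $i+j=k+l$ one has $i+j-|i-l|-|j-l|=2\min(i,j,k,l)$. The remaining equations therefore become
\begin{equation}\label{cubic}
(\omega'+kc')v_k=k\sum_{i+j=k+l}\min(i,j,k,l)\,v_iv_jv_l+O(a^2),\qquad k\geq1.
\end{equation}
At $a=0$ this is the traveling wave equation for the cubic model of \cite{BH}, whose bifurcations are studied in \cite{Cac}.

After division by $\beta^{k-1}$, \eqref{cubic} is an equation between series in $(a^2,\beta^2)$. At $a=\beta=0$ it reads
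\begin{equation*}
\omega'+c'=1,\qquad\omega'+2c'=4,\qquad(k-2)z_k=k\sum_{\substack{i+j=k+1\\ i,j\geq2}}z_iz_j\quad(k\geq3).
\end{equation*}
This system is triangular and nondegenerate. So $\omega'$, $c'$ and the $z_k$ are determined to all orders, and $z_3=3$ at the origin. Let $\Omega_j=\omega+jc$. The next terms of \eqref{cubic} for $k=1,2$ give, up to $O(a^4+a^2\beta^4)$,
\begin{equation}\label{freq}
\begin{aligned}
\Omega_1&=1+a^2(1+2\beta^2),&\qquad\Omega_2&=1+a^2(4+16\beta^2),\\
\omega&=1-a^2(2+12\beta^2),&c&=a^2(3+14\beta^2).
\end{aligned}
\end{equation}

\smallskip
\emph{The characteristics.} Averaging in $\tau$, order by order in $a$, gives an odd graded substitution $x=\bar x+A(\tau,\bar x)$ which turns $\dot x=U(\omega t,x)$ into $\dot{\bar x}=-a^2s(\bar x)$. One has $A=-2a\sum v_k\sin(k\bar x-\tau)+O(a^2)$. To second order, $-a^2s$ is the $\tau$-average of $U+AU_x$. Thus
\begin{align*}
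s&=c'-2\sum_{j,l}\min(j,l)\,v_jv_l\cos((j-l)\bar x)+O(a^2)\\
&=1+10\beta^2-4\beta\cos\bar x-12\beta^2\cos2\bar x+O(a^2+\beta^3).
\end{align*}
Let $\kappa$ be the harmonic mean of $a^2s$, and let $\Xi$ be the odd solution of $\kappa\Xi'=a^2s(\Xi)$. Then
\begin{equation}\label{kappa}
\kappa=a^2(1+2\beta^2)+O(a^4+a^2\beta^4),\qquad\Xi(\xi)=\xi-4\beta\sin\xi+O(\beta^2+a^2\beta).
\end{equation}
The series $X=\Xi+A(\tau,\Xi)$ satisfies $\cD X=U(\tau,X)$. So $\chi=X-\xi$ is odd and graded, and $\cF(\chi)=0$. Moreover
\begin{equation*}
J^{-2}=(\Xi')^{-2}\Big(1+4a\sum_kkv_k\cos(k\Xi-\tau)\Big)+O(a^2).
\end{equation*}
The coefficient of $e^{i(2\xi-\tau)}$ receives $8a\beta$ from $(\Xi')^{-2}$, $-4a\beta$ from the phase of the term $k=1$, and $4a\beta$ from the term $k=2$. Hence
\begin{equation}\label{Z}
(J^{-2})_{1,2}=8a\beta\,\big(1+O(a^2+\beta^2)\big).
\end{equation}

\smallskip
\emph{The detuning.} We claim that
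\begin{equation}\label{detune}
\omega+2\kappa-1=\tfrac13a^6-8a^2\beta^2+O(a^8+a^4\beta^2+a^2\beta^4).
\end{equation}
The term $-8a^2\beta^2$ comes from \eqref{freq} and \eqref{kappa}. It remains to consider $\beta=0$, where $U$ is the traveling wave. The quantity to be computed is then a correction to an eigenvalue of the linearized operator. These eigenvalues are expanded to high order in \cite{CCZ}; we give a short direct computation.

For $\beta=0$, $\chi$ depends only on $\theta=\xi-\tau$. Let $\nu=\omega+\kappa$. Let $T_{k,l}$, $k,l\neq0$, be the matrix of $i\cR$ in the basis $e^{il\theta}$. It equals $-2k$ times the coefficient of $e^{i(k\theta-l\theta')}$ in $\Lambda$. By the grading, $T_{k,l}=O(a^{|k|+|l|})$ if $kl<0$. On functions of mean zero $(\Hi+\cR)^2=-I$, and therefore
\begin{equation}\label{square}
2\sgn(k)\,T_{k,l}=-\sum_jT_{k,j}T_{j,l}\qquad\text{if } kl>0.
\end{equation}
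Iterating this identity gives $T_{k,l}=O(a^{|k|+|l|+2})$ if $kl>0$.

The pull-back $\phi=-\nu\chi''$ of $U_x$ satisfies $(\nu l-\sgn l)\phi_l=(T\phi)_l$ and $\phi_l=O(a^{|l|})$. So $\phi_l=O(a^{|l|+2})$ for $|l|\geq2$. That is, $\chi=-2a'\sin\theta+O(a^4)$ with $a'=a+O(a^3)$. Put $q=2a'\cos\frac{\theta+\theta'}2$ and $\vartheta=\frac{\theta-\theta'}2$. Up to $O(a^4)$,
\begin{equation*}
\Lambda=\log\frac{\sin(\vartheta-q\sin\vartheta)}{\sin\vartheta}=-q\cos\vartheta-\frac{q^2}2-\frac{q^3}3\cos\vartheta .
\end{equation*}
To leading order this gives
\begin{equation}\label{T}
T_{1,-1}=-T_{-1,1}=a^2,\qquad T_{2,-1}=\tfrac23a^3,\qquad T_{-1,2}=-\tfrac13a^3 .
\end{equation}

Next, $\partial_\beta U|_{\beta=0}$ solves the linearized equation, and so does its part with $k-n=1$. The pull-back of that part is a multiple of $e^{i\tau}\sum\phi_le^{il\theta}$, where now $\phi_2=1$ and
\begin{equation*}
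(\nu l-\omega-\sgn l)\phi_l=(T\phi)_l .
\end{equation*}
For $l\neq2$ the factor on the left is nonzero at $a=0$, and for $l=-1$ it equals $-1$. Hence $\phi_l=O(a^{|l|+2})$ for $l\neq2$, and $\phi_{-1}=-T_{-1,2}+O(a^5)$. The equation for $l=2$, together with \eqref{square} and \eqref{T}, gives up to $O(a^8)$
\begin{equation*}
\omega+2\kappa-1=T_{2,2}+T_{2,-1}\phi_{-1}=-\tfrac32T_{2,-1}T_{-1,2}=\tfrac13a^6 .
\end{equation*}
This proves \eqref{detune}.

The two leading terms in \eqref{detune} have opposite signs. The equation $\omega+2\kappa=1$ therefore has a real formal solution $\beta=a^2(1+O(a^2))/\sqrt{24}$. Along it, $a=\epsilon+O(\epsilon^3)$ is a power series in $\epsilon=\sqrt\kappa$. This defines the series $\chi$ of the lemma, and
\begin{equation*}
\chi=-2\epsilon\sin(\xi-\tau)-4\beta\sin\xi+O(\epsilon^3).
\end{equation*}
Statement (a) follows from \eqref{Z}. To first order, the term $-4\beta\sin\xi$ adds $-2\beta(\cos\xi+\cos\xi')$ to $\Lambda$. This does not affect $\cR$ on functions of mean zero. So (b) follows from \eqref{T} and the bounds on $T_{k,l}$.

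\smallskip
\emph{Derivatives in the parameters.} We use $a_1=a$ and $a_2=a\beta$ as parameters of the family. We differentiate first, and restrict to $\omega+2\kappa=1$ afterwards. Let $g_j$ be the pull-back of $\partial V/\partial a_j$. Since $V$ is graded and divisible by $a$, the series $f_j$ and $g_j$ contain no negative powers of $\epsilon$ and have the leading terms stated in (c). Differentiating the equation for $U$ gives
\begin{equation*}
\cL g_j=\frac{\partial\Omega_1}{\partial a_j}F_1+\frac{\partial\Omega_2}{\partial a_j}F_2,\qquad\text{that is,}\qquad E_{jl}=a_l\frac{\partial\Omega_l}{\partial a_j}.
\end{equation*}
By \eqref{freq}, $E=O(\epsilon^2)$ and $\det E=32a_1^2a_2^2(1+O(\epsilon))$. This is (c).

By \eqref{freq} and \eqref{kappa}, the Jacobian of $(\omega,\kappa)$ with respect to $(a_1^2,a_2^2)$ equals $8+O(\epsilon)$. So there is a derivative $\partial$ in the parameters such that $\partial\omega=0$ and $\partial\kappa\neq0$. We multiply it by a power of $\epsilon$ so that no negative powers occur. Then $\partial U$ solves the linearized equation. Differentiating $\cD X=U(\tau,X)$ shows that its pull-back is
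\begin{equation*}
f_*=J^2\big(\cD(\partial X/J)-\partial\kappa\big).
\end{equation*}
Thus $\langle J^{-2}f_*\rangle=-\partial\kappa\neq0$, which is (d).
\end{proof}

The last lemma identifies the singularity. On the line, an $L^\infty$ bound for solutions of \eqref{BH} is proved in \cite{BN}.

\begin{lemma}\label{le:bounded}
A maximal solution $u\in C([0,T^*);H^2(\T))$ of \eqref{BH} with $T^*<\infty$ breaks at $T^*$.
\end{lemma}

\begin{proof}
The identity $\frac{\diff}{\diff t}\|u_{xx}\|_2^2=-5\int u_xu_{xx}^2$ shows that $u_x$ is not bounded below on $[0,T^*)\times\T$.

To bound $u$, we may assume that it has mean zero. A suitable primitive $\Psi$ satisfies $\Psi_t+\frac12\Psi_x^2=\Hi\Psi$. By conservation of the $L^2$ norm, $|\Hi\Psi(x)-\Hi\Psi(x')|\leq\|u(0)\|_2|x-x'|^{1/2}$. Along any path $x(t)$,
\begin{equation*}
\frac{\diff}{\diff t}\Psi(t,x(t))=\tfrac12\dot x^2+\Hi\Psi-\tfrac12(\dot x-u)^2 .
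\end{equation*}
So a characteristic minimizes $\int_I(\frac12\dot x^2+\Hi\Psi)$ among paths with the same endpoints, on every compact interval $I\subset[0,T^*)$. Let $\bar v$ be the average of $\dot x$ on $I$, and let $D=\int_I|\dot x-\bar v|^2$. Comparison with the straight path gives $D\leq C|I|(|I|D)^{1/4}$, that is, $D\leq C|I|^{5/3}$. By Campanato's criterion, $\dot x=u(t,x(t))$ is H\"older continuous of exponent $\frac13$ on $[0,T^*)$, with a constant depending only on $\|u(0)\|_2$. Hence $\|u(t)\|_\infty\leq\|u(0)\|_\infty+Ct^{1/3}$.
\end{proof}

\end{document}
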